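\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\RN{\mathbb{R}^N}
\def\e{\varepsilon}
\def\ul{\mathrm{ul}}
\def\bh{\bar{h}}
\def\calH{\mathcal{H}}
\def\calD{\mathcal{D}}
\def\calA{\mathcal{A}}
\def\calR{\mathcal{R}}
\def\calN{\mathcal{N}}
\def\calP{\mathcal{P}}
\def\tR{\widetilde{\mathcal{R}}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Supercritical heat equation]{A supercritical semilinear heat equation\\ below the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $\partial_tu=\Delta u+|u|^{p-1}u$ in $\RN$, where $N\ge3$ and $p\ge(N+2)/(N-2)$, with an initial function $\phi$ in the uniformly local space $L^q_{\ul}$.
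If $q<p+1$, this space is supercritical for the scaling and does not control the energy.
We ask whether every solution on $(0,1]$ with small $\|\phi\|_{q,\ul}$, sign-changing or not, obeys the linear smoothing estimate $\|u(1)\|_\infty\le C\|\phi\|_{q,\ul}$.
We prove that this is true for some $q<p+1$ if and only if $p$ is none of the Sobolev exponents $(n+2)/(n-2)$, $3\le n\le N$.
For every such $p$ it follows that, in a range of $q$ reaching strictly below $p+1$, a bounded initial function has only one solution, while a generic initial function in $L^q(\RN)$ has no local solution at all.
The proof is based on a weighted energy which decays at a definite rate when $2(p+1)/(p-1)$ is not an integer.
\end{abstract}
\maketitle

\section{Introduction and main results}
The subject of this paper is the Cauchy problem
\begin{equation}\label{P}
\begin{cases}
\partial_tu=\Delta u+|u|^{p-1}u & \textrm{in}\ \RN\times(0,T],\\
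u(x,0)=\phi(x) & \textrm{in}\ \RN,
\end{cases}
\end{equation}
where $p>1$ and neither $\phi$ nor $u$ is assumed to have a sign.
Let $q_c:=N(p-1)/2$, and let $p_S:=(N+2)/(N-2)$ if $N\ge3$ and $p_S:=\infty$ otherwise.
The classical results on solutions in $C([0,T],L^q)\cap L^\infty_{\rm loc}((0,T],L^\infty)$ are due to Weissler~\cite{W80}, Brezis--Cazenave~\cite{BC96} and Haraux--Weissler~\cite{HW82}. See also \cite[Section~15]{QS07}.

\begin{proposition}\label{known}
Let $1\le q<\infty$.\\
(i) If $q>q_c$ or $q=q_c>1$, then every $\phi\in L^q(\RN)$ has a unique local solution.\\
(ii) If $q<q_c$, then some nonnegative $\phi\in L^q(\RN)$ has no nonnegative local solution.\\
(iii) If $q<q_c$ and $p<p_S$, then there is a positive self-similar solution with $\phi=0$.
\end{proposition}

The exponent $q_c$ comes from the scaling
\begin{equation}\label{scale}
u_\lambda(x,t):=\lambda^{2/(p-1)}u(\lambda x,\lambda^2t).
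\end{equation}
In the doubly critical case $q=q_c=1$, Miyamoto~\cite{M21} found a logarithmic integrability condition for solvability which is sharp for nonnegative solutions, and Torebek~\cite{T26} showed that uniqueness fails.

For $q<q_c$, Proposition~\ref{known} leaves both existence and uniqueness undecided.
Part (ii), like the necessary condition of Baras--Pierre~\cite{BP85}, concerns nonnegative solutions only.
This restriction is serious: for $p<p_S$, Cazenave--Dickstein--Naumkin--Weissler~\cite{CDNW1,CDNW2} found nonnegative initial functions with no nonnegative solution and infinitely many sign-changing ones.
Part (iii) requires $p<p_S$.
Between $p_S$ and the Joseph--Lundgren exponent, Glogi\'c--Hofmanov\'a--Lange--Luongo~\cite{GHLL} obtained nonuniqueness for certain singular initial functions.

When $p>p_S$, a second exponent $p+1<q_c$ enters through the energy
\[
\int\Big(\frac12|\nabla u|^2-\frac1{p+1}|u|^{p+1}\Big)dx.
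\]
By the monotonicity formula of Giga--Kohn~\cite{GK85,GK87}, a solution whose initial energy is small at a large scale becomes small at the corresponding time. See \cite{CDZ07,BS15,S17}.
If $q<p+1$, the $L^q$ norm controls neither term of the energy, and nothing prevents a solution from starting with infinite energy, even when $\phi=0$.
One may therefore expect that $q=p+1$ is the limit for results of this kind.
We show that it is a true barrier for only $N-2$ values of $p$, namely those in
\[
\calP:=\Big\{\frac{n+2}{n-2}\ \Big|\ n=3,\ldots,N\Big\}.
\]

We use the notation
\[
\beta:=\frac1{p-1},\qquad m:=\frac{2(p+1)}{p-1}=2+4\beta.
\]
Thus $p\ge p_S$ means $m\le N$, and in this case $p\in\calP$ means that $m$ is an integer.
Let $B(z,r)$ be the open ball, let $S(t)\phi:=G_t*\phi$ with $G_t(x):=(4\pi t)^{-N/2}e^{-|x|^2/4t}$, and let
\[
\|\phi\|_{q,\ul}:=\sup_{z\in\RN}\|\phi\|_{L^q(B(z,1))}.
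\]

\begin{definition}\label{D}
Let $1\le q<\infty$.\\
(i) A function $u$ is an $L^q_{\ul}$-solution of (\ref{P}) on $(0,T]$ if it solves the equation classically, it is bounded on $\RN\times[t,T]$ for each $t>0$, $\sup_{0<t\le T}\|u(t)\|_{q,\ul}<\infty$, and $u(t)\to\phi$ in $L^1_{\rm loc}(\RN)$ as $t\downarrow0$.\\
(ii) We say that $(\mathrm{S}_q)$ holds if there are $\e_0,C>0$, depending only on $N$, $p$ and $q$, such that every $L^q_{\ul}$-solution on $(0,1]$ with $\|\phi\|_{q,\ul}\le\e_0$ satisfies $\|u(1)\|_\infty\le C\|\phi\|_{q,\ul}$.
\end{definition}

The class in (i) contains the class of Proposition~\ref{known}.
Our main result is the following dichotomy.

\begin{theorem}\label{A}
Let $N\ge3$ and $p\ge p_S$.
Then $(\mathrm{S}_q)$ holds for some $q<p+1$ if and only if $p\notin\calP$.
More precisely:\\
(i) If $p\notin\calP$, then there is $q_0=q_0(N,p)<p+1$ such that $(\mathrm{S}_q)$ holds for all $q\ge q_0$.
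Moreover, if $\|\phi\|_{q,\ul}\le\e_0$, then
\begin{equation}\label{AE}
\|u(1)-S(1)\phi\|_\infty\le C\|\phi\|_{q,\ul}^{(p+1)/2}.
\end{equation}
(ii) $(\mathrm{S}_q)$ fails for $1\le q<q_1:=\lfloor m\rfloor(p-1)/2$.
If $p\in\calP$, then $q_1=p+1$.
If $p\notin\calP$ and $1\le q<q_1$, then there is a positive $L^q_{\ul}$-solution with $\phi=0$.
\end{theorem}

Our second result concerns uniqueness and solvability. It is summarized in Table~\ref{tab}.
For $\phi\in L^\infty(\RN)$ we denote by $U$ the usual bounded solution and by $T_\phi$ its maximal existence time.

\begin{theorem}\label{B}
Let $N\ge3$, $p>p_S$, $p\notin\calP$ and $q\ge q_0$.\\
(i)(Uniqueness) If $\phi\in L^\infty(\RN)$ and $u$ is an $L^q_{\ul}$-solution on $(0,T]$, then $T<T_\phi$ and $u=U$.\\
(ii)(Continuous dependence) Let $\phi\in L^\infty(\RN)$, and let $u_j$ be $L^q_{\ul}$-solutions on $(0,T]$ whose initial functions satisfy $\|\phi_j-\phi\|_{q,\ul}\to0$.
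Then $\|u_j(t)-U(t)\|_\infty\to0$ for $0<t<\min\{T,T_\phi\}$.\\
(iii)(Nonexistence) If $q<q_c$, then the set of $\phi\in L^q(\RN)$ which have a local $L^q_{\ul}$-solution is meagre in $L^q(\RN)$.
The nonnegative compactly supported function $\phi_0\in L^q(\RN)$ given by (\ref{phi0}) has no such solution.\\
(iv)(Decay) Let $q<q_c$, $\phi\in L^q(\RN)$ and $t_\phi:=(\|\phi\|_q/\e_0)^{q(p-1)/(q_c-q)}$.
Every $L^q_{\ul}$-solution which exists up to time $t_\phi$ extends globally, and $\|u(t)\|_\infty\le Ct^{-N/(2q)}\|\phi\|_q$ for $t\ge t_\phi$.
\end{theorem}

\begin{table}[t]
\small
\begin{tabular}{|l||c|c|c|c|}
\hline
range of $q$ & $[1,q_1)$ & $[q_1,q_0)$ & $[q_0,q_c)\ni p+1$ & $[q_c,\infty)$\\
\hline\hline
$(\mathrm{S}_q)$ & fails & undecided & holds & holds\\
\hline
uniqueness for $\phi\in L^\infty$ & fails & undecided & holds & holds\\
\hline
solvability for all $\phi\in L^q$ & not treated & not treated & fails & holds\\
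\hline
\end{tabular}
\medskip
\caption{$L^q_{\ul}$-solutions of (\ref{P}) for $p>p_S$, $p\notin\calP$.}\label{tab}
\end{table}

\begin{remark}
(i) For $q<q_c$, $(\mathrm{S}_q)$ is an a priori estimate and not an existence theorem.
It says that the small scales of $\phi$ either destroy the solution early or have no effect at leading order.
Its constants do not depend on $\sup_t\|u(t)\|_{q,\ul}$.\\
(ii) The point of both theorems is the range $q_0\le q<p+1$, where the energy method is not available.
Larger $q$ are covered because $L^q_{\ul}\subset L^{q_0}_{\ul}$.\\
(iii) We have $p+1-q_1=(m-\lfloor m\rfloor)(p-1)/2$.
Hence the gap $p+1-q_0$ must close as $p$ increases to a point of $\calP$, even if one only asks for uniqueness.\\
(iv) We do not determine the best value of $q_0$.
For $p\in\calP$ and $q<p+1$ we disprove $(\mathrm{S}_q)$, but we do not decide the uniqueness question.
The examples in Theorem~\ref{A}~(ii) depend on $\lfloor m\rfloor$ variables only, so they use the uniformly local setting when $\lfloor m\rfloor<N$.
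\end{remark}

We now describe the method.
Think of a solution which starts from $\phi=0$ and is bounded in $L^q_{\ul}$ with $q$ close to $p+1$.
Its energy should diverge only slowly as $t\downarrow0$.
It then dissipates little, so it is almost stationary, and the scaling suggests that its energy sits on a set of codimension close to $m$.
On the other hand, a stationary energy distribution which attains this codimension is a cone around each of its points.
It is therefore carried by an affine subspace, and $m$ must be an integer.

We make this quantitative in two steps.
First we prove that the local $L^{p+1}$ norm of any $L^q_{\ul}$-solution grows, on average in time, at most like $t^{-\alpha(p+1-q)}$ as $t\downarrow0$.
Next we weight the energy of $u-S(t)\phi$ by $(1+\Theta)^{-\eta}$, where $\Theta$ is its scale invariant density at a scale comparable to $\sqrt t$.
Up to terms controlled by $\phi$, this weighted energy decays like $t^{-c_0}$, where $c_0>0$ does not depend on $q$.
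If $\alpha(p+1-q)<c_0$, nothing that the solution does near $t=0$ survives.

The relevance of the condition $m\notin\mathbb{Z}$ for this equation was observed by Wang--Wei~\cite[Section~6]{WW}.
They used Marstrand's theorem and stationary measures in the sense of Moser~\cite{Mo03} to exclude defect measures for sequences of solutions with bounded energy.
Under the same condition, Fu--Wang--Zhang~\cite{FWZ} obtained improved regularity for stationary solutions.
Our Lemma~\ref{L32} is a differential version of the quantitative stratification of Cheeger--Naber~\cite{CN13}, and Lemma~\ref{L42} is a quantitative version of the cone argument above.
The results of \cite{WW,FWZ} presuppose a bound on the energy, which is exactly what is missing here.
To our knowledge the weighted energy and its decay are new.

Five sections follow.
Section~2 collects facts on the Giga--Kohn energy.
Sections~3 and~4 carry out the two steps just described.
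Theorem~\ref{A} is proved in Section~5 and Theorem~\ref{B} in Section~6.

\section{Preliminaries}
We write $f(u):=|u|^{p-1}u$ and $F(u):=|u|^{p+1}/(p+1)$.
Positive constants $C,c$ depend only on $N$ and $p$, except that in Sections~5 and~6 they may also depend on $q$.
Further dependence is shown by a subscript; in particular $C_u$ may depend on the solution.
We localize with the weight
\[
\rho(x):=(1+|x-z|^2)^{-N},
\]
where $z\in\RN$ is arbitrary. No constant depends on $z$.
Note that $S(t)\rho\le C\rho$ for $t\le C$.
We also use the kernels
\[
k(x):=(1+|x|^2)^{-4N},\qquad k_r(x):=r^{-N}k(x/r),\qquad \tilde k(x):=(1+|x|^2)k(x).
\]
They satisfy $k*k\le Ck$ and
\begin{equation}\label{peetre}
(1+|x|)|\nabla k|+|\nabla^2k|\le Ck,\qquad k(x+y)\le C(1+|y|)^{8N}k(x).
\end{equation}
The next estimate is Young's inequality on unit cubes. See Maekawa--Terasawa~\cite{MT06}.

\begin{proposition}\label{P21}
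For $1\le r\le s\le\infty$ and $0<t\le1$,
\[
\|S(t)\phi\|_{s,\ul}+\|k_{\sqrt t}*\phi\|_{s,\ul}\le Ct^{-\frac N2(\frac1r-\frac1s)}\|\phi\|_{r,\ul}.
\]
\end{proposition}

Let $u$ be an $L^q_{\ul}$-solution on $(0,T]$.
By parabolic regularity, $\nabla u$, $\nabla^2u$, $u_t$ and $\nabla u_t$ are bounded on $\RN\times[t,T]$ for each $t>0$.
This justifies all differentiations and integrations by parts below.
For $a\in\RN$ and $0<\tau<b\le T$ put
\[
w(y):=\tau^\beta u(a+\sqrt\tau y,b-\tau),\qquad V(y):=\tau^{\beta+1}u_t(a+\sqrt\tau y,b-\tau),
\]
and $Z:=-\tau\partial_\tau w$. Then
\begin{equation}\label{Z}
Z=V-\tfrac12y\cdot\nabla w-\beta w=\Delta w-\tfrac12y\cdot\nabla w-\beta w+f(w).
\end{equation}
With $\la\psi\ra:=\int\psi(y)G_1(y)dy$ we define
\[
\Xi:=\la|\nabla w|^2+\beta w^2\ra,\qquad \zeta:=\la Z^2\ra^{1/2},\qquad \Phi(a,b,\tau):=\tfrac12\Xi-\la F(w)\ra .
\]
The function $\Phi$ is the Giga--Kohn energy. In the original variables,
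\begin{equation}\label{Phi}
\Phi(\cdot,t+\tau,\tau)=\tau^{m/2}S(\tau)\Big[\frac12|\nabla u(t)|^2-F(u(t))+\frac\beta{2\tau}u(t)^2\Big].
\end{equation}

\begin{lemma}\label{L22}
(i) $\tau\partial_\tau\Phi=\zeta^2$ and $m\Phi=\Xi-2\beta\la wZ\ra=\la|w|^{p+1}\ra-\frac m2\la wZ\ra$.\\
(ii) $0\le\Phi\le\Xi\le C(\Phi+\zeta^2)$.\\
(iii) If $t+2\tau\le T$, then $\tau^{2\beta}S(2\tau)[u(t)^2]\le CS(\tau)[\Phi(\cdot,t+\tau,\tau)]$.
\end{lemma}
\begin{proof}
The identities (i) are those of \cite{GK85}; multiply (\ref{Z}) by $ZG_1$ and by $wG_1$.
Since $u$ and $\nabla u$ are bounded near $t=b$, we have $\Phi\to0$ as $\tau\to0$. Hence $\Phi\ge0$.
The remaining inequalities in (ii) follow from the definition and from (i).
Finally, (\ref{Phi}) gives
\[
S(\tau)\Phi(\cdot,t+\tau,\tau)=2^{-m/2}\Phi(\cdot,t+2\tau,2\tau)+\tfrac\beta4\tau^{2\beta}S(2\tau)[u(t)^2],
\]
which implies (iii).
\end{proof}

We need the following form of $\e$-regularity. Compare \cite{CDZ07}.

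\begin{lemma}\label{L23}
There is $\e_1>0$ with the following property.
If $T\ge10$ and, for some $s\in[1,2]$,
\[
\int(|\nabla u|^2+u^2)(x,s)\,e^{-|x-x_0|}dx\le\e_1,
\]
then $|u|\le4^\beta$ in $B(x_0,1)\times[4,8]$.
\end{lemma}
\begin{proof}
For $b\in[3,9]$ and $\tau\le1$ we have $\Phi(a,b,\tau)\le\Phi(a,b,b-s)\le C\e_1e^{|a-x_0|}$.
By Lemma~\ref{L22}~(iii),
\begin{equation}\label{morrey}
\tau^{2\beta}S(2\tau)[u(t)^2](x)\le C\e_1\quad\textrm{for}\ |x-x_0|\le2,\ t\in[3,8],\ \tau\le1.
\end{equation}
Let $d(x,t):=\min\{2-|x-x_0|,\sqrt{t-3}\}$, and let $(x_1,t_1)$ maximize $d^{2\beta}|u|$ on this cylinder.
Suppose that the maximum exceeds $4^\beta$.
Then $r:=|u(x_1,t_1)|^{-1/(2\beta)}\le d(x_1,t_1)/2$, and hence $|u|\le4^\beta r^{-2\beta}$ in $B(x_1,r)\times(t_1-r^2,t_1]$.
The interior gradient estimate gives $|u(\cdot,t_1)|\ge r^{-2\beta}/2$ in $B(x_1,cr)$.
For small $\e_1$ this contradicts (\ref{morrey}) with $\tau=r^2$.
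\end{proof}

\section{Growth of the energy}
In Sections~3 and~4 we assume that $m<N$ and $m\notin\mathbb{Z}$, and that $u$ is an $L^q_{\ul}$-solution on $(0,1]$.
Let $n:=\lfloor m\rfloor$, so that $n<m<n+1\le N$.
Let $\lambda_1\ge\cdots\ge\lambda_N\ge0$ be the eigenvalues of the matrix $B:=\la\nabla w\otimes\nabla w\ra$.
The first lemma says that an almost self-similar and almost stationary solution depends on at least $n+1$ variables.

\begin{lemma}\label{L31}
There are constants $C$ and $C_1$ such that
\begin{gather}
\la|y|^2(|\nabla w|^2+w^2)\ra+\la V^2\ra\le C(\Xi+\zeta^2),\label{mom}\\
\Xi\le C_1(\lambda_{n+1}+\zeta^2+\la V^2\ra).\label{rank}
\end{gather}
\end{lemma}
\begin{proof}
Let $\pi$ be an orthogonal projection of rank $l$, and let $\chi:=l-|\pi y|^2/2$.
Multiplying (\ref{Z}) by $(\pi y\cdot\nabla w)G_1$ and by $\chi wG_1$, we get
\begin{align*}
\la\chi(\tfrac12|\nabla w|^2+\tfrac\beta2w^2-F(w))\ra-\la|\pi\nabla w|^2\ra&=\la Z\,\pi y\cdot\nabla w\ra,\\
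\la\chi(|\nabla w|^2+\beta w^2-|w|^{p+1})\ra+\tfrac12\la\chi w^2\ra&=-\la Z\chi w\ra.
\end{align*}
We eliminate $|w|^{p+1}$. The terms with $w^2$ cancel, and we obtain a variant of the Pohozaev identity of \cite{GK85}:
\begin{multline}\label{poh}
\Big(1-\frac lm\Big)\tr B+\frac1{2m}\la|\pi y|^2|\nabla w|^2\ra\\
=\la|(I-\pi)\nabla w|^2\ra-\Big\la Z\Big(\pi y\cdot\nabla w+\frac{\chi w}{p+1}\Big)\Big\ra.
\end{multline}
Let $Y:=\la|y|^2|\nabla w|^2\ra$.
Apply the Gaussian Hardy inequality $\la|y|^2\psi^2\ra\le C\la|\nabla\psi|^2+\psi^2\ra$ to $w$ and to $y_iw$.
This gives $\la|y|^2w^2\ra\le C\Xi$ and $\la|y|^4w^2\ra\le C(Y+\Xi)$.
Hence the last term of (\ref{poh}) is at most $C\zeta(Y+\Xi)^{1/2}$ in absolute value.
Taking $\pi=I$, we find
\begin{equation}\label{Y}
Y\le C(\tr B+\zeta\Xi^{1/2}+\zeta^2).
\end{equation}
Together with (\ref{Z}) this proves (\ref{mom}).

Next let $\pi$ be the projection onto the first $n$ eigenvectors of $B$.
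Since $n<m$, (\ref{poh}) gives $\tr B\le C(\lambda_{n+1}+\zeta\Xi^{1/2}+\zeta^2)$.
By (\ref{Z}) we have $\la w^2\ra\le C(\la V^2\ra+\zeta^2+Y)$.
These two inequalities, (\ref{Y}) and Young's inequality imply (\ref{rank}).
\end{proof}

\begin{lemma}\label{L32}
There are $\gamma\ge p+1$ and $d_0\in(0,1)$, depending only on $N$ and $p$, such that for $0<\tau<b\le1$,
\[
\tau\partial_\tau\int\Phi^\gamma\rho\,da\ge\frac{m+d_0}2\int\Phi^\gamma\rho\,da-C\int\Phi^{\gamma-1}\la V^2\ra\rho\,da.
\]
\end{lemma}
\begin{proof}
We may assume $u(b-\tau)\not\equiv0$, so that $\Xi>0$ for all $a$.
Let $D:=\sqrt\tau\nabla_a$ and $\theta:=\zeta/\Xi^{1/2}$.
Since $Dw=\nabla w$, we have $D\Phi=-\la Z\nabla w\ra$.
If we differentiate at fixed $x=a+\sqrt\tau y$, then $D$ multiplies the Gaussian by $y/2$ and, by (\ref{Z}), sends $Z$ to $\nabla w/2$.
Therefore
\[
D^2\Phi=-\tfrac12B-\tfrac12\la Z\,y\otimes\nabla w\ra.
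\]
From these formulas and (\ref{mom}) we obtain
\[
|D\Phi|\le\theta\Xi,\quad |D^2\Phi+\tfrac12B|\le C(\theta+\theta^2)\Xi,\quad |DB|+|D\Xi|\le C(1+\theta)\Xi.
\]

Fix $\e>0$ and $d_0\in(0,1)$ such that $(n+1)/(1+2C_1\e)=m+3d_0$, and let $M:=(B+\e\Xi I)^{-1}$.
If $\lambda_{n+1}\ge\Xi/(2C_1)$, then $\tr(MB)\ge m+3d_0$.
Otherwise $\zeta^2+\la V^2\ra\ge\Xi/(2C_1)$ by (\ref{rank}).
In both cases
\[
\tr(MB)\ge m+3d_0-C(\zeta^2+\la V^2\ra)/\Xi.
\]
The Cauchy--Schwarz inequality gives $(\xi\cdot D\Phi)^2\le\zeta^2B\xi\cdot\xi$ for all $\xi\in\RN$.
Taking $\xi=MD\Phi$, we get $MD\Phi\cdot D\Phi\le\zeta^2$.
Also $|M|\le C/\Xi$, $|DM|\le C(1+\theta)/\Xi$ and $|D\rho|\le C\rho$.
Thus, for any $\gamma>1$,
\begin{align*}
D\cdot(\rho\Phi^\gamma MD\Phi)
&\le\rho\gamma\Phi^{\gamma-1}\zeta^2+\rho\Phi^\gamma\big(-\tfrac12\tr(MB)+C(\theta+\theta^2)\big)\\
&\le\rho\Big((\gamma+C_2)\Phi^{\gamma-1}\zeta^2-\frac{m+2d_0}2\Phi^\gamma+C_2\Phi^{\gamma-1}\la V^2\ra\Big).
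\end{align*}
Here we used $C\theta\le d_0/2+C\theta^2$ and $\Phi\le\Xi$. The constant $C_2$ does not depend on $\gamma$.
The vector field on the left is $O(\rho)$, so the integral of the right-hand side over $\RN$ is nonnegative.
Choose $\gamma\ge p+1$ so large that $\gamma(m+2d_0)\ge(\gamma+C_2)(m+d_0)$.
Since $\tau\partial_\tau\Phi^\gamma=\gamma\Phi^{\gamma-1}\zeta^2$, the assertion follows.
\end{proof}

\begin{proposition}\label{P33}
There is $\alpha=\alpha(N,p)>0$ such that, if $q=p+1-\delta\ge2$ and $0<\alpha\delta\le1$, then
\[
\frac1t\int_{3t/2}^{7t/4}\int|u|^{p+1}\rho\,dxds\le C_ut^{-\alpha\delta}\quad\textrm{for}\ 0<t\le\tfrac14.
\]
\end{proposition}
\begin{proof}
The function $K(t):=1+\sup_a\Phi(a,1,1-t)$ is finite and nonincreasing on $(0,1/2]$.
For $0<t_1<t_2\le1/2$ let
\[
\sigma:=(t_2-t_1)/4,\qquad X:=K(t_1)/\sigma,\qquad I:=(t_1+2\sigma,t_1+3\sigma).
\]
In this proof $\alpha_1,\alpha_2,\ldots$ are positive exponents depending only on $N$ and $p$.

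Lemma~\ref{L22}~(ii) and (\ref{mom}) give $\Xi+\la V^2\ra\le C(\Phi+\zeta^2)$.
We integrate this in $\tau$ with $b=1$ and sum over unit balls. The result is
\begin{equation}\label{dis}
\int_{t_1}^{t_2}\int(u_t^2+|\nabla u|^2+u^2)\rho\,dxdt\le CK(t_1).
\end{equation}
For $b\in(t_1+2\sigma,t_2)$ and $\tau\le\sigma$ it follows that
\[
\Phi(a,b,\tau)\le\frac1\sigma\int_\sigma^{2\sigma}\Xi(a,b,\tau')d\tau'\le CX^{1+N/2}.
\]
Let $\mathcal{J}(\tau):=\int_{t_1+2\sigma}^{t_2}\int\Phi^\gamma\rho\,dadb$.
Since $\la V^2\ra=\tau^{1+m/2}S(\tau)[u_t^2]$, Lemma~\ref{L32} and (\ref{dis}) give
\[
\tau\mathcal{J}'\ge\frac{m+d_0}2\mathcal{J}-CX^{\alpha_1}\tau^{1+m/2},\qquad \mathcal{J}(\sigma)\le CX^{\alpha_1}.
\]
Because $d_0<2$, we conclude that $\mathcal{J}(\tau)\le CX^{\alpha_2}\tau^{(m+d_0)/2}$ for $\tau\le\sigma$.

Let $u^\tau(t):=\tau\Delta S(\tau)u(t)$.
Then $|u^\tau|^2\le C\tau S(2\tau)|\nabla u|^2$ and $|u^\tau|^2\le CS(2\tau)u^2$.
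By (\ref{dis}), Lemma~\ref{L22}~(iii) and Jensen's inequality, for $\tau\le\sigma$,
\[
\int_I\int|u^\tau|^2\rho\le CX\tau,\qquad \int_I\int|u^\tau|^{2\gamma}\rho\le CX^{\alpha_2}\tau^{-2\beta\gamma+(m+d_0)/2}.
\]
We interpolate with $\vartheta:=(p-1)/(2\gamma-2)$.
Since $1-\vartheta+\vartheta(m/2-2\beta\gamma)=0$, we get $\int_I\int|u^\tau|^{p+1}\rho\le CX^{\alpha_3}\tau^{\vartheta d_0/2}$.
Now $u-S(\tau)u=-\int_0^\tau u^{\tau'}d\tau'/\tau'$, so $u-S(\tau)u$ obeys the same bound.
Choose $\tau=X^{-\alpha_4}\le\sigma$ with $\alpha_4$ so large that this bound is at most $C/X\le C\sigma$.
By Proposition~\ref{P21}, $\|S(\tau)u(t)\|_{p+1,\ul}^{p+1}\le C_u\tau^{-N\delta/(2q)}$.
Altogether,
\begin{equation}\label{av}
\frac1\sigma\int_I\int|u|^{p+1}\rho\,dxdt\le C_uX^{\alpha_5\delta}.
\end{equation}

Let $\alpha:=2\alpha_5$.
By Lemma~\ref{L22}~(i), $m\Phi=\la|w|^{p+1}\ra+\frac m4\tau\partial_\tau\la w^2\ra$.
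We take $b=1$ and average over $I$.
Here $\la w^2\ra\le C_u$ because $q\ge2$. Hence
\[
K(t_2)\le C_uX^{1/2}+\frac{C_u}\sigma\le\frac12K(t_1)+\frac{C_u}{t_2-t_1}.
\]
Iterating along the times $\frac t2(1+(2/3)^j)$, $j\ge0$, on which $K$ is bounded, we obtain $K(t)\le C_u/t$.
The assertion is now (\ref{av}) with $t_1=t$ and $t_2=2t$.
\end{proof}

\section{A weighted energy}
Let
\[
h:=S(t)\phi,\qquad v:=u-h,\qquad e:=\tfrac12|\nabla v|^2-F(u),\qquad \bh:=k_{\sqrt t}*|\phi|.
\]
Then $v_t=\Delta v+f(u)$ and $|h|+\sqrt t|\nabla h|+t|h_t|\le C\bh$.
A direct calculation gives
\begin{equation}\label{ids}
\begin{gathered}
e_t=-v_t^2+\dv(v_t\nabla v)-f(u)h_t,\\
\dv(\nabla v\otimes\nabla v)-\nabla e=v_t\nabla v+f(u)\nabla h,\\
|u|^{p+1}=|\nabla v|^2+vv_t-\tfrac12\Delta v^2+f(u)h.
\end{gathered}
\end{equation}
Our first task is to find a nonnegative energy density for $v$.

\begin{lemma}\label{L41}
There is $C_0>0$ such that, for $(1+\beta)t\le1$,
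\[
\mu:=S(\beta t)\Big[e(t)+\frac{v(t)^2}{2t}\Big]+\nu\ge0,\qquad\textrm{where}\ \ \nu:=C_0\bh^{p+1}.
\]
\end{lemma}
\begin{proof}
Fix $a$, let $b:=(1+\beta)t$ and $0<\tau\le\beta t$.
In this proof $w$ and $H$ denote the rescalings of $v$ and $h$ as in Section~2, and $Z$, $\zeta$, $\Xi$ are formed with this $w$.
Then $Z=\Delta w-\frac12y\cdot\nabla w-\beta w+f(w+H)$.
Let $\Pi:=\la|w+H|^{p+1}\ra$ and $\Psi:=\Xi/2-\Pi/(p+1)$.
By (\ref{peetre}),
\[
\la|H|^{p+1}+|\tau\partial_\tau H|^{p+1}\ra\le C\tau^{m/2}\bh(a,t)^{p+1}.
\]
Multiplying the equation by $wG_1$, we get $\Pi=\Xi+\la wZ\ra+\la f(w+H)H\ra$. Hence
\[
m\Psi=\tfrac12(\Xi+\Pi)-(2\beta+\tfrac12)\big(\la wZ\ra+\la f(w+H)H\ra\big).
\]
By Young's inequality, $\Pi\le4m\Psi+C\zeta^2+C\tau^{m/2}\bh(a,t)^{p+1}$.
Therefore, for a small fixed $\e>0$,
\begin{align*}
\tau\partial_\tau\Psi&=\zeta^2-\la f(w+H)\tau\partial_\tau H\ra\ge\zeta^2-\e\Pi-C\tau^{m/2}\bh(a,t)^{p+1}\\
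&\ge-4m\e\Psi-C\tau^{m/2}\bh(a,t)^{p+1}.
\end{align*}
We multiply by $\tau^{4m\e-1}$ and integrate from $\tau=0$, where $\Psi$ vanishes.
This gives $\Psi\ge-C\tau^{m/2}\bh(a,t)^{p+1}$.
For $\tau=\beta t$ this is the assertion.
\end{proof}

We abbreviate $S:=S(\beta t)$ and define
\begin{gather*}
A:=S[\nabla v\otimes\nabla v],\quad g:=\tr A,\quad J:=S[v_t\nabla v],\quad \omega:=S[v^2],\quad P:=S[|u|^{p+1}],\\
R:=S[tv_t^2+v^2/t],\qquad E:=S[|u|^p\bh]+\nu,\qquad \calR:=R+E.
\end{gather*}
By (\ref{peetre}) we have $t|\nu_t|+\sqrt t|\nabla\nu|+t|\Delta\nu|+S\nu\le C\nu$.
Hence (\ref{ids}) yields
\begin{gather}
t\mu_t=-R_1+t\dv J+\beta t\Delta\mu+O(E),\label{a}\\
g=m\mu-\beta\Delta\omega+O(\calR),\qquad P=m\mu-\tfrac m4\Delta\omega+O(\calR),\label{b}\\
\dv(A-\mu I)=J-\frac{\nabla\omega}{2t}+O\Big(\frac E{\sqrt t}\Big),\label{c}
\end{gather}
where $R_1:=S[tv_t^2-vv_t+v^2/(2t)]$. Moreover, for every $\e>0$,
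\begin{equation}\label{d}
R/6\le R_1\le2R,\quad \omega\le tR,\quad t|J|^2\le gR,\quad E\le\e P+C_\e\nu.
\end{equation}

Let $\kappa\ge1$ and $0<\eta\le1/4$ be parameters, and let $t$ be so small that $r:=\kappa\sqrt t\le1$ and $(1+\beta)t\le1$.
We define
\begin{gather*}
\Theta:=r^m\,k_r*\mu,\qquad W:=(1+\Theta)^{-\eta},\qquad W_1:=\frac{\Theta W}{1+\Theta},\\
\calH(t):=\int\mu W\rho\,dx,\qquad \calA(t):=r^{-m}\int\Theta W_1\rho\,dx,\qquad \calD(t):=\calA(t)+\int\calR W\rho\,dx.
\end{gather*}
The function $\calH$ is the weighted energy.
Until $\kappa$ and $\eta$ are fixed, $C$ and $c$ are independent of them.

To study these quantities at a given time, we apply the scaling (\ref{scale}) with $\lambda=r$ and rescale $\rho$ accordingly.
It leaves $\Theta$, $W$ and (\ref{a})--(\ref{d}) unchanged, and it multiplies $\calH$, $\calA$, $\calD$ and $\int\nu\rho$ by a common factor.
In the new variables $t=\kappa^{-2}$ and $\Theta=k*\mu$.
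We keep the letter $r$ for the original value of $\kappa\sqrt t$. The rescaled weight then satisfies
\[
|\nabla\rho|+|\Delta\rho|\le Cr\rho,\qquad \rho(x+y)\le C(1+r|y|^{2N})\rho(x).
\]
Let $\tR:=\tilde k*\calR$.
On a unit ball each of $\Theta$, $W$, $W_1$, $\tR$ and $\rho$ varies by a bounded factor.
Furthermore, $\int_{B(x,1)}\mu\le C\Theta(x)$ and $|\nabla\Theta|+|\Delta\Theta|\le C\Theta$.

By (\ref{peetre}), $W(x+y)\le C(1+|y|)^{2N}W(x)$. Hence $\tilde k*(W\rho)\le CW\rho$.
We also have $k*W_1\le CW_1$.
Indeed, where $\Theta\le1$ we use $k*W_1\le k*\Theta\le C\Theta$, and elsewhere we use $k*W_1\le k*W\le CW$.
It follows that $k*(W_1\rho)\le C(W_1+rW)\rho$. Consequently,
\begin{equation}\label{w}
\int\tR W\rho\le C\int\calR W\rho,\qquad c\int\mu W_1\rho\le\calA\le C\int\mu W_1\rho+Cr\calH.
\end{equation}
We use (\ref{b}) in the following weak form:
\begin{equation}\label{weak}
\int g\varphi=m\int\mu\varphi+O\Big(\int\calR(|\varphi|+|\Delta\varphi|)\Big),
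\end{equation}
and the same with $P$ in place of $g$.
In particular, $k*g+k*P\le C(\Theta+\tR)$.

The quantity
\[
Q(a):=-\int A(x)(x-a)\cdot\nabla k(x-a)\,dx=8N\int\frac{A(x)(x-a)\cdot(x-a)}{(1+|x-a|^2)^{4N+1}}dx
\]
is nonnegative and measures how far the energy distribution is from a cone with vertex $a$.
The next lemma says that it cannot be small at most points of the distribution.

\begin{lemma}\label{L42}
In the rescaled variables,
\[
\int\frac{\mu QW}{1+\Theta}\rho\ge c\calA-C_\kappa\int\calR W\rho-Cr\calH.
\]
\end{lemma}
\begin{proof}
We may assume $\mu\not\equiv0$, so that $\Theta>0$.
Fix a nonzero $\chi_0\in C_c^\infty(B(0,1))$.
For $x_0\in\RN$ let
\[
\chi(x):=\chi_0(x-x_0)^2,\qquad \bar\mu:=\int\chi\mu,\qquad \bar A:=\int\chi A.
\]
Until the last paragraph, $\Theta$ and $\tR$ are evaluated at $x_0$.
Suppose that $\bar\mu>0$.
Let $\bar x$ and $\Sigma$ be the mean and the covariance matrix of the probability density $\chi\mu/\bar\mu$.
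Let $\xi_1,\ldots,\xi_N$ be orthonormal eigenvectors of $\Sigma$, with eigenvalues $\sigma_1,\ldots,\sigma_N$.
Since $\int\chi(a)\mu(a)(x-a)\otimes(x-a)\,da\ge\bar\mu\Sigma$ for every $x$, we have
\begin{equation}\label{cov}
\bar\mu\tr(\bar A\Sigma)\le C\int\chi\mu Q.
\end{equation}

Let $0<\e<1$ and $l_i(x):=\xi_i\cdot(x-\bar x)$.
We test (\ref{c}) with the vector field $\chi l_i\xi_i$.
By (\ref{d}), $\int\chi|J|\le C\kappa(\Theta+\tR)^{1/2}\tR^{1/2}$. Hence
\[
|\bar A\xi_i\cdot\xi_i-\bar\mu|\le\int|l_i||\nabla\chi|(g+\mu)+\e\Theta+C_{\e,\kappa}\tR.
\]
We have $|\nabla\chi|\le C\chi^{1/2}$, and (\ref{weak}) gives $\int\chi l_i^2(g+\mu)\le C(\sigma_i\Theta+\tR)$.
Thus the integral above is at most $C(\sigma_i\Theta+\tR)^{1/2}(\Theta+\tR)^{1/2}$.
We obtain
\begin{align*}
|\bar A\xi_i\cdot\xi_i-\bar\mu|&\le C\e\Theta+C_{\e,\kappa}\tR&&\textrm{if}\ \sigma_i\le\e^2,\\
0\le\bar A\xi_i\cdot\xi_i&\le\e^{-2}\tr(\bar A\Sigma)&&\textrm{if}\ \sigma_i>\e^2.
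\end{align*}
So $\tr\bar A$ is close to an integer multiple of $\bar\mu$.
On the other hand, $\tr\bar A=m\bar\mu+O(\tR)$ by (\ref{weak}).
With $d:=\mathrm{dist}(m,\mathbb{Z})>0$ we conclude that
\[
d\bar\mu\le C\e\Theta+N\e^{-2}\tr(\bar A\Sigma)+C_{\e,\kappa}\tR.
\]
We multiply by $\bar\mu/\Theta\le C$ and use (\ref{cov}). For every $0<\lambda<1$,
\[
d(2\lambda\bar\mu-\lambda^2\Theta)\le d\,\frac{\bar\mu^2}\Theta\le C\e\Theta+\frac C{\e^2\Theta}\int\chi\mu Q+C_{\e,\kappa}\tR.
\]
This also holds when $\bar\mu=0$.

Finally we multiply by $W_1\rho$ and integrate in $x_0$.
By (\ref{w}), $\int\bar\mu W_1\rho\ge c\calA-Cr\calH$. Hence
\[
\big(d(c\lambda-\lambda^2)-C\e\big)\calA\le\frac C{\e^2}\int\frac{\mu QW}{1+\Theta}\rho+C_{\e,\kappa}\int\calR W\rho+Cr\calH.
\]
It remains to choose first $\lambda$ and then $\e$ small, both independently of $\kappa$ and $\eta$.
\end{proof}

\begin{lemma}\label{L43}
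There are $\kappa$, $\eta$ and $c_1>0$, depending only on $N$ and $p$, with the following property.
For every $\e>0$ there is $t_\e=t_\e(N,p)>0$ such that
\[
t\calH'+c_1\calD\le\e\calH+C_\e\int\nu\rho\,dx\quad\textrm{for}\ 0<t\le t_\e.
\]
\end{lemma}
\begin{proof}
We work in the rescaled variables. We have
\begin{equation}\label{H'}
t\calH'=\int t\mu_tW\rho-\eta\int\frac{\mu W\rho}{1+\Theta}\,t\Theta_t.
\end{equation}
Note that $|\nabla(W\rho)|+|\Delta(W\rho)|\le C(\eta W_1+rW)\rho$, and that $t|J|\le\kappa^{-2}g+R$ by (\ref{d}).
Also $|\Delta(W_1\rho)|\le CW_1\rho$ and $|\Delta(W\rho)|\le CW\rho$.
Hence (\ref{a}), (\ref{weak}) and (\ref{w}) give
\begin{multline}\label{first}
\int t\mu_tW\rho\le-\frac16\int RW\rho+C\int EW\rho\\
+C(\eta+r)\int\calR W\rho+C\eta\kappa^{-2}\calA+Cr\calH.
\end{multline}

Next we estimate $\Theta_t$ at a point $a$.
We write $k$ for $k(x-a)$ under the integral sign. Then
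\[
t\Theta_t=\frac12\int\big((m-N)k-(x-a)\cdot\nabla k\big)\mu\,dx+k*(t\mu_t).
\]
By (\ref{a}), the last term is at least $-C\kappa^{-2}\Theta-C\tR$.
With the vector field $X:=(x-a)k(x-a)$, the integral equals
\[
Q(a)+\int(m\mu-g)k+\int(A-\mu I):\nabla X.
\]
The second term is $O(\tR)$ by (\ref{weak}).
Since $|X|\le(k\tilde k)^{1/2}$ and $|\nabla X|\le Ck$, (\ref{c}) and (\ref{d}) show that the third term is bounded in absolute value by
\[
C\kappa(k*g)^{1/2}\tR^{1/2}+C\kappa\tR\le C\kappa^{-2}\Theta+C_\kappa\tR.
\]
Therefore
\begin{equation}\label{second}
t\Theta_t\ge\tfrac12Q-C\kappa^{-2}\Theta-C_\kappa\tR.
\end{equation}

The averages of $\mu/(1+\Theta)$ over unit balls are bounded.
Hence $\int\mu(1+\Theta)^{-1}\tR W\rho\le C\int\calR W\rho$ by (\ref{w}).
Inserting (\ref{first}), (\ref{second}) and Lemma~\ref{L42} into (\ref{H'}), we get
\begin{multline*}
t\calH'\le-\Big(\frac16-C_\kappa\eta-Cr\Big)\int\calR W\rho-\eta(c-C\kappa^{-2})\calA\\
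+C\int EW\rho+Cr\calH.
\end{multline*}
We fix first $\kappa$ large and then $\eta$ small. For small $r$,
\[
t\calH'+2c_1\calD\le C\int EW\rho+Cr\calH.
\]
By (\ref{d}) and (\ref{weak}), for every $\e'>0$,
\[
\int EW\rho\le\e'\int PW\rho+C_{\e'}\int\nu\rho\le C\e'(\calH+\calD)+C_{\e'}\int\nu\rho.
\]
The assertion follows if $\e'$ and $r=\kappa\sqrt t$ are small.
\end{proof}

From now on $\kappa$ and $\eta$ are fixed, and constants may depend on them.
The dissipation $\calD$ controls $\calH$ directly only where $\Theta$ is not small.
The remaining region is handled by $\e$-regularity.

\begin{lemma}\label{L44}
There is $t_1=t_1(N,p)>0$ such that, for $t\le t_1$, $s\in[t,2t]$ and $s'\in[4t,8t]$,
\[
\calH(s')\le C\big(\calD(s)+\calD(s')\big).
\]
\end{lemma}
\begin{proof}
We now rescale so that $t=1$.
The preceding estimates remain valid at the times $s$ and $s'$, since their scales are comparable to $1$.
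Let $\Pi(x_0):=\int_{B(x_0,1)}|u(x,s')|^{p+1}dx$.
By (\ref{weak}) and $S(W\rho)\le CW\rho$, at time $s'$ we have
\[
\calH\le C\int PW\rho+C\calD\le C\int\Pi W\rho+C\calD,\qquad \Pi\le Ck*P\le C(\Theta+\tR).
\]
Let $\Gamma:=\Theta W_1+\tR W$.
By (\ref{w}) it suffices to prove that
\begin{equation}\label{pt}
\Pi(x_0)W(x_0,s')\le C\big(\Gamma(x_0,s)+\Gamma(x_0,s')\big)\quad\textrm{for all}\ x_0\in\RN.
\end{equation}
Let $\e_2>0$ be a small constant. We distinguish three cases.

If $\Theta(x_0,s')\ge1$, then $W\le2W_1$ at $(x_0,s')$, and (\ref{pt}) holds.

If $\Theta(x_0,s')<1$ and $(\Theta+\tR)(x_0,s)\ge\e_2$, then $(\Theta W)(x_0,s')\le1\le C_{\e_2}\Gamma(x_0,s)$.
Again (\ref{pt}) holds.

Finally let $(\Theta+\tR)(x_0,s)<\e_2$.
Then $\bh(x_0,s)^{p+1}\le C\e_2$, because $\calR\ge\nu$. Hence
\[
\int(|\nabla u|^2+u^2)(x,s)e^{-|x-x_0|}dx\le C(k*g+\tR+\bh^2)(x_0,s)\le\e_1
\]
if $\e_2$ is small.
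By Lemma~\ref{L23}, $|u(\cdot,s')|\le C$ in $B(x_0,1)$.
There $|u|^{p+1}\le C(v^2+\bh^{p+1})$, so $\Pi(x_0)\le C\tR(x_0,s')$.
This proves (\ref{pt}).
\end{proof}

\begin{proposition}\label{P45}
Let $q=p+1-\delta\ge2$ with $\delta>0$, and let $\calN(t):=\|\phi\|_{q,\ul}^{p+1}\,t^{-N\delta/(2q)}$.
There are $c_0,t_0>0$, depending only on $N$ and $p$, such that for $0<t\le t_0$,
\begin{gather}
\calH(s_2)+c_1\int_{s_1}^{s_2}\calD\frac{ds}s\le C\big(\calH(s_1)+\calN(t)\big)\quad\textrm{if}\ t\le s_1\le s_2\le8t,\label{gron}\\
\calH(8t)\le8^{-c_0}\calH(t)+C\calN(t).\label{rec}
\end{gather}
\end{proposition}
\begin{proof}
By Proposition~\ref{P21}, $\int\nu\rho\le C\calN$.
Lemma~\ref{L43} with $\e=1$ and Gronwall's inequality give (\ref{gron}).
Integrating Lemma~\ref{L43} with a general $\e\le1$ and using (\ref{gron}), we get
\[
\calH(8t)+c_1\int_t^{8t}\calD\frac{ds}s\le(1+C\e)\calH(t)+C_\e\calN(t).
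\]
By (\ref{gron}), and by Lemma~\ref{L44} averaged over $s$ and $s'$,
\[
\calH(8t)\le C_3\int_t^{8t}\calD\frac{ds}s+C\calN(t).
\]
Thus $(1+c_1/C_3)\calH(8t)\le(1+C\e)\calH(t)+C_\e\calN(t)$.
A small fixed $\e$ gives (\ref{rec}).
\end{proof}

\section{The smoothing estimate}
\begin{proof}[Proof of Theorem~\ref{A}~(i)]
Since $p\notin\calP$, we have $m<N$ and $m\notin\mathbb{Z}$.
Let $\alpha$ and $c_0$ be as in Propositions~\ref{P33} and~\ref{P45}, and let $\alpha_*:=\max\{\alpha,\beta,N\}$.
We fix $\delta>0$ with
\[
\delta<\min\{1,p-1\},\qquad \alpha_*\delta<\min\{1,c_0\},
\]
and put $q_0:=p+1-\delta$.
By H\"older's inequality it suffices to treat $q=q_0$.
Let $u$ be an $L^q_{\ul}$-solution on $(0,1]$, and write $\|\phi\|:=\|\phi\|_{q,\ul}\le1$.

\smallskip
\emph{Step 1: growth of $\calH$ as $t\downarrow0$.}
Since $q>p$, the function $f(u(t))$ is bounded in $L^{q/p}_{\ul}$.
We may therefore let the initial time tend to $0$ in Duhamel's formula, and we get $v(t)=\int_0^tS(t-s)f(u(s))ds$.
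Hence $\|v(t)\|_{q/p,\ul}\le C_ut$.
Since $q/p<2<q$ and $\|v(t)\|_{q,\ul}\le C_u$, interpolation gives
\begin{equation}\label{L2}
\|v(t)\|_{2,\ul}^2\le C_ut^{(q-2)/(p-1)}=C_ut^{1-\beta\delta}.
\end{equation}
By (\ref{ids}),
\[
m\mu=S\Big[|u|^{p+1}-\frac m4\partial_tv^2+\frac m4\Delta v^2+\frac m{2t}v^2\Big]+O(E).
\]
The function $S(\beta t)\rho$, its time derivative and its Laplacian are $O(\rho)$.
We multiply by $\rho$, integrate over $\RN\times(3t/2,7t/4)$, and integrate by parts.
By Proposition~\ref{P33}, (\ref{d}) and (\ref{L2}),
\[
\frac1t\int_{3t/2}^{7t/4}\calH\,ds\le\frac1t\int_{3t/2}^{7t/4}\int\mu\rho\,dxds\le C_ut^{-\alpha_*\delta}.
\]
With (\ref{gron}) this gives $\calH(t)\le C_ut^{-\alpha_*\delta}$ for all small $t$.

\smallskip
\emph{Step 2: a bound independent of the solution.}
Iterating (\ref{rec}), we get, for $t\le t_0$ and $j\ge1$,
\[
\calH(t)\le8^{-jc_0}\calH(8^{-j}t)+C\sum_{i=1}^j8^{-ic_0}\calN(8^{-i}t).
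\]
Since $\alpha_*\delta<c_0$, the first term tends to $0$ as $j\to\infty$ by Step~1, and the series converges.
Hence $\calH(t)\le C\calN(t)$, and this constant does not depend on $u$.
Let $t_*:=t_0/8$; we may assume $10t_*\le1$. By (\ref{gron}),
\[
\sup_{t_*\le t\le8t_*}\calH(t)+\int_{t_*}^{8t_*}\calD\,dt\le C\|\phi\|^{p+1},
\]
uniformly in the center $z$ of $\rho$.
For $t\in[t_*,8t_*]$ the finite number $\Theta^*:=\|\Theta(t)\|_\infty$ satisfies
\[
\Theta^*\le C\sup_z\int\mu\rho\le C(1+\Theta^*)^\eta.
\]
Thus $\Theta^*\le C$ and $W\ge c$. By (\ref{b}),
\begin{equation}\label{small}
\int_{t_*}^{8t_*}\int(|\nabla v|^2+v^2)\rho\,dxdt\le C\int_{t_*}^{8t_*}\int(\mu+\calR)\rho\,dxdt\le C\|\phi\|^{p+1}.
\end{equation}

\smallskip
\emph{Step 3: conclusion.}
For $t\ge t_*$ we have $|h|+|\nabla h|\le C\|\phi\|$.
Let $\|\phi\|\le\e_0$ with $\e_0$ small.
By (\ref{small}), for each $z$ there is $s\in[t_*,2t_*]$ at which the hypothesis of Lemma~\ref{L23}, rescaled by $\sqrt{t_*}$, holds around $z$.
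Hence $|u|\le C$ in $\RN\times[4t_*,8t_*]$.
In this strip $|v_t-\Delta v|=|f(u)|\le C|v|+C\|\phi\|^p$.
The local $L^2$--$L^\infty$ estimate for linear parabolic equations and (\ref{small}) give
\[
\|v(8t_*)\|_\infty\le C\|\phi\|^{(p+1)/2}.
\]
In particular $\|u(8t_*)\|_\infty\le C\|\phi\|$.
If $\e_0$ is small, comparison with spatially constant solutions gives $\|u(t)\|_\infty\le C\|\phi\|$ for $8t_*\le t\le1$.
This is $(\mathrm{S}_q)$.
Finally, $\|v(1)\|_\infty\le\|v(8t_*)\|_\infty+C\|\phi\|^p$ by Duhamel's formula, which proves (\ref{AE}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}~(ii)]
Let $n:=\lfloor m\rfloor\le N$ and $x':=(x_1,\ldots,x_n)$.

If $p\in\calP$, then $n=m$, $p=(n+2)/(n-2)$ and $q_1=p+1$.
The Aubin--Talenti functions
\[
u_\lambda(x):=\lambda^{\frac{n-2}2}\Big(1+\frac{\lambda^2|x'|^2}{n(n-2)}\Big)^{-\frac{n-2}2}
\]
are bounded stationary solutions in $\RN$.
As $\lambda\to\infty$, we have $\|u_\lambda\|_\infty\to\infty$, while $\|u_\lambda\|_{q,\ul}\to0$ for every $q<2n/(n-2)=p+1$.
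Hence $(\mathrm{S}_q)$ fails.

If $p\notin\calP$, then $2\beta<n<m$.
This means that $p>1+2/n$ and that $p$ is Sobolev subcritical in dimension $n$.
By Proposition~\ref{known}~(iii) in $\mathbb{R}^n$, there is a positive solution $u(x',t)$ with $\|u(t)\|_{L^q(\mathbb{R}^n)}\to0$ as $t\downarrow0$ for $1\le q<n(p-1)/2=q_1$.
Regarded as a function on $\RN$, it is an $L^q_{\ul}$-solution with $\phi=0$.
In particular $(\mathrm{S}_q)$ fails.
\end{proof}

\section{Uniqueness and nonexistence}
For $t>0$ let
\[
[\phi]_t:=\sup_{z\in\RN}\Big(t^{-N/2}\int_{B(z,\sqrt t)}|\phi|^qdx\Big)^{1/q}.
\]
The scaling (\ref{scale}) preserves the class of $L^q_{\ul}$-solutions.
Hence Theorem~\ref{A}~(i) takes the following form: if $u$ exists on $(0,t]$ and $t^\beta[\phi]_t\le\e_0$, then
\begin{equation}\label{sc}
\|u(t)\|_\infty\le C[\phi]_t,\qquad \|u(t)-S(t)\phi\|_\infty\le Ct^{1/2}[\phi]_t^{(p+1)/2}.
\end{equation}

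\begin{proof}[Proof of Theorem~\ref{B}]
(ii) Fix a small $s>0$.
As $j\to\infty$ we have $[\phi_j]_s\to[\phi]_s\le C\|\phi\|_\infty$, and $S(s)\phi_j\to S(s)\phi$ uniformly.
Also $\|U(s)-S(s)\phi\|_\infty\le C_\phi s$.
By (\ref{sc}),
\[
\limsup_{j\to\infty}\|u_j(s)-U(s)\|_\infty\le C_\phi s^{1/2}.
\]
Let $t<\min\{T,T_\phi\}$.
The function $U$ is bounded on $[0,t]$, and the flow is Lipschitz continuous in $L^\infty$ near $U$.
Hence $\limsup_j\|u_j(t)-U(t)\|_\infty\le C_{\phi,t}s^{1/2}$ for all small $s$.
Letting $s\downarrow0$, we obtain the assertion.

(i) By (ii) with $u_j=u$, we have $u=U$ for $t<\min\{T,T_\phi\}$.
Since $u$ is bounded on $[t,T]$ for each $t>0$, $U$ cannot blow up at a time $T_\phi\le T$.

(iii) For $\psi\in C_c^\infty(\RN)$ and $\tau>0$ let
\[
\Lambda(\psi,\tau):=\tau^{m/2}\int\Big(\frac12|\nabla\psi|^2-F(\psi)+\frac\beta{2\tau}\psi^2\Big)G_\tau\,dx.
\]
We claim that, if $\Lambda(\psi,\tau)<0$, then no initial function in some $L^q_{\ul}$-neighborhood of $\psi$ has a solution on $(0,2\tau]$.
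Otherwise there are solutions $u_j$ on $(0,2\tau]$ whose initial functions converge to $\psi$.
Let $U$ be the bounded solution with initial function $\psi$.
By (ii) and parabolic regularity, $u_j(t)\to U(t)$ in $W^{1,\infty}(\RN)$ for small $t>0$.
By (\ref{Phi}) and Lemma~\ref{L22}~(ii), the integral defining $\Lambda$ is nonnegative when $\psi$ is replaced by $u_j(t)$.
Letting $j\to\infty$ and then $t\downarrow0$, we get $\Lambda(\psi,\tau)\ge0$.
This contradiction proves the claim.

Fix a nonnegative $\psi_0\in C_c^\infty(\RN)$ with $\Lambda(\psi_0,1)<0$; a large multiple of any nonzero nonnegative bump function will do.
For $\psi\in C_c^\infty(\RN)$ let $\psi_\lambda:=\psi+\lambda^{-2\beta}\psi_0(\cdot/\lambda)$.
As $\lambda\downarrow0$ we have $\Lambda(\psi_\lambda,\lambda^2)\to\Lambda(\psi_0,1)<0$.
Moreover $\psi_\lambda\to\psi$ in $L^q(\RN)$, because $q<q_c$ means $N/q>2\beta$.
By the claim, for each $T>0$ the set of $\phi\in L^q(\RN)$ having a solution on $(0,T]$ is nowhere dense.
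Taking the union over $T=1/j$, we obtain the first assertion.

For the second assertion let
\begin{equation}\label{phi0}
\phi_0(x):=\sum_{i=1}^\infty\lambda_i^{-2\beta}\psi_0(x/\lambda_i),\qquad \lambda_i:=2^{-i^2}.
\end{equation}
This function is nonnegative, has compact support and belongs to $L^q(\RN)$. As $j\to\infty$,
\[
\|\lambda_j^{2\beta}\phi_0(\lambda_j\cdot)-\psi_0\|_{q,\ul}\le C_{\psi_0}\Big(\sum_{i<j}\Big(\frac{\lambda_j}{\lambda_i}\Big)^{2\beta}+\sum_{i>j}\Big(\frac{\lambda_i}{\lambda_j}\Big)^{\frac Nq-2\beta}\Big)\to0.
\]
If $\phi_0$ had a solution on $(0,T]$, these rescaled functions would have solutions on $(0,T/\lambda_j^2]$.
This contradicts the claim for $\psi_0$ and $\tau=1$.

(iv) We have $[\phi]_t\le t^{-N/(2q)}\|\phi\|_q$, and hence $t^\beta[\phi]_t\le\e_0$ for $t\ge t_\phi$.
By (\ref{sc}), the asserted bound holds for $t\ge t_\phi$ as long as the solution exists.
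In particular the solution does not blow up.
\end{proof}

\end{document}
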